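\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}[1]{\mathrm{O}(#1)}
\newcommand{\SO}[1]{\mathrm{SO}(#1)}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nrd}{Nrd}

\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{obs}[lemma]{Observation}

\begin{document}

\subjclass[2020]{Primary: 57S17, 57S25. Secondary: 57Q10, 57R67, 19A31.}
\title{Finite Symmetries of Spheres in Dimensions Four and Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group acting locally linearly on a homology $4$-sphere is isomorphic to a subgroup of $\OO5$, whether or not it preserves the orientation. The corresponding statement fails one dimension higher: we construct a smooth action on $S^5$ of a group of odd order which is not a subgroup of $\OO6$, or even of $\OO{11}$.
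\end{abstract}

\maketitle

A basic question about a finite group acting on $S^n$ is whether it can also act linearly there. (All actions in this paper are effective.) For $n\le 2$ every action is conjugate to a linear one. For locally linear actions on $S^3$ the same is true by geometrization ({\it cf.} \cite{KL}, \cite{DL}). On $S^4$ there are smooth actions with knotted fixed sets, so one can only hope that the group, and not the action, is linear.

Mecchia and Zimmermann \cite{MZ1}, \cite{MZ2} showed that a finite group acting locally linearly on a homology $4$-sphere and preserving orientation embeds in $\SO5$, with the possible exception of certain $2$-fold extensions of subgroups of $\SO4$. The main theorem of Chen, Kwasik and Schultz \cite{CKS} removes this exception. They left open the locally linear and smooth cases of the following statement (\cite[Conjecture 2 and Problem 1]{CKS}; see also \cite[Question 1]{Chen}).

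\medskip
\noindent{\bf Conjecture.} {\it A finite group acting on $S^4$, with some elements reversing the orientation, embeds in $\OO5$.}
\medskip

Our first result settles both cases, for all homology spheres.

\begin{thm}\label{thm:A}
Let a finite group $G$ act locally linearly on an integral homology $4$-sphere, with orientation character $w\colon G\to\{\pm1\}$. Then there is an injective homomorphism $\rho\colon G\to\OO5$ with $\det\rho=w$.
\end{thm}

The case $w=1$ is Theorem 1 of \cite{CKS}, which our proof does not use. Local linearity cannot be omitted, because certain Milnor groups $Q(8p,q)\not\subset\OO5$ act topologically on $S^4$ \cite{CKS}. A strategy for making those actions locally linear was proposed in \cite{CKS}, and Theorem 2 of that paper studies the actions which would result. By Theorem \ref{thm:A} there are none.

It remains to ask whether the dimension can be raised.

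\medskip
\noindent{\bf Problem} (\cite[Problem 3]{CKS}){\bf .} {\it Find the least $n$ such that some finite group not embeddable in $\SO{n+1}$ acts smoothly (or locally linearly) on $S^n$, preserving orientation.}
\medskip

Zimmermann \cite{Z} constructed topological actions on $S^n$ of groups not contained in $\OO{n+1}$, for every $n>5$. These are not locally linear, and he asked whether a smooth example exists in any dimension. Our second result provides one.

\begin{thm}\label{thm:B}
There is a group $G=(\ZZ_7\times\ZZ_{769})\rtimes P$, with $P$ nonabelian of order $27$, which acts smoothly and orientation preservingly on $S^5$ and is not isomorphic to a subgroup of $\OO{11}$. All isotropy groups of the action have order $1$ or $3$.
\end{thm}

\begin{cor}
In both the smooth and the locally linear category, the answer to the Problem is $n=5$. It is also $5$ if orientation reversing elements are allowed and $\SO{n+1}$ is replaced by $\OO{n+1}$.
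\end{cor}

Section 1 proves Theorem \ref{thm:A}. The division into cases according to a normal subgroup follows \cite{MZ2}, and the use of the Atiyah--Bott theorem comes from \cite{CKS}. The new point is that the tangent representation at an orbit of two points always extends to the whole group. An induction theorem reduces this to a statement about dicyclic groups, which we prove by examining the {\it signs} of Reidemeister torsions. The positivity of torsion at quaternionic characters, on which this rests, is familiar from the space form problem ({\it cf.} \cite{Ma}).

Section 2 proves Theorem \ref{thm:B}. The idea of doing equivariant surgery on a Brieskorn manifold is due to Petrie \cite{Pe}. Our group is an odd order analogue of $Q(8p,q)$, and the calculation of its finiteness obstruction is in the spirit of Milgram \cite{Mg} and Madsen \cite{Ma}.

\section{Locally linear actions on homology $4$-spheres}

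In this section $\Sigma$ is a closed topological $4$-manifold with the integral homology of $S^4$, the finite group $G$ acts locally linearly on $\Sigma$, and $G^+=\ker w$. Representations are real unless stated otherwise. We write $T_x$ for the faithful representation of $G_x$ given by a linear chart at $x$.

We recall some known results. By Smith theory the fixed set of a $p$-group is a mod $p$ homology sphere. For a subgroup of prime order of $G^+$ it is $S^0$ or $S^2$. Put $n(L)=\dim\Sigma^L$, with $\dim\emptyset=-1$. For an elementary abelian $p$-group $N$, Borel's formula \cite[XIII.2.3]{Bo} reads
$$4-n(N)=\sum_{|N:L|=p}\bigl(n(L)-n(N)\bigr).$$
When $p=2$, the same formula for the action of $N/L$ on $\Sigma^L$ shows that there is a $5$-dimensional representation $U_N$ with $\dim U_N^L=n(L)+1$ for every $L\subset N$. Its character is invariant under the normalizer of $N$. We also need the following theorem (\cite[Theorem 1.1]{MZ1}; see \cite{MZ2} for the locally linear setting).

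\medskip
{\bf Mecchia--Zimmermann Theorem}: {\it A nonabelian finite simple group acting locally linearly on $\Sigma$ is isomorphic to $A_5$ or $A_6$.}
\medskip

The first lemma is a more precise form of \cite[Lemma 3]{MZ2}.

\begin{lemma}\label{lem:sphere}
Suppose that $G$ preserves a $2$-sphere $S$ which is the fixed set of a subgroup of prime order of $G^+$. Then $G$ has representations $U_S$ and $\nu_S$, of dimensions $3$ and $2$, with the following properties. For every $x\in S$, the restriction of $\nu_S$ to $G_x$ is the normal plane of $S$ in $T_x$, and the restriction of $U_S\oplus\nu_S$ is $T_x\oplus\RR$. Moreover, $U_S\oplus\nu_S$ is faithful and has determinant $w$.
\end{lemma}

\begin{proof}
The action on $S$ is conjugate to an orthogonal action, and this defines $U_S$. Let $\phi\colon\Sigma\setminus S\to\RR/\ZZ$ represent a generator of $H^1(\Sigma\setminus S;\ZZ)\cong\ZZ$, and let $g$ act on this group by the sign $\epsilon(g)$. The map $\epsilon(g)\,\phi\circ g-\phi$ lifts to a real function $u_g$, and $\epsilon(h)\,u_g\circ h+u_h-u_{gh}$ is constant. Hence $\phi'=\phi+|G|^{-1}\sum_g u_g$ satisfies $\phi'\circ h=\epsilon(h)\phi'+\mathrm{const}$ for every $h$. In other words, $\phi'$ is equivariant for an isometric action of $G$ on the circle. This defines $\nu_S$.

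A small circle in the normal plane at $x$ is mapped by $\phi'$ with degree $\pm1$, equivariantly for $G_x$. Such a map preserves rotation angles up to sign, so the two representations of $G_x$ have the same character. This proves the statements about $T_x$. An element of the kernel of $U_S\oplus\nu_S$ fixes $x$ and acts trivially on $T_x$, so it is trivial. Finally, $w=\det U_S\cdot\epsilon$ by Alexander duality.
\end{proof}

The heart of the matter is the next statement.

\begin{prop}\label{prop:ext}
If $\{x,y\}$ is an orbit of $G$ with two points, then $T_x$ extends from $G_x$ to a representation of $G$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:A}, assuming Proposition \ref{prop:ext}]
Suppose first that $G^+$ contains an involution $t$ which is central in $G$. If some such involution fixes a $2$-sphere, Lemma \ref{lem:sphere} applies. Otherwise $t$ is unique, because by Borel's formula the three involutions of a group $\ZZ_2^2$ cannot all have fixed set $S^0$. Write $\Sigma^t=\{x,y\}$. Let $E$ extend $T_x$ to $G$ (so $E=T_x$ if $G_x=G$), and put $\rho=E\oplus(w\cdot\det E)$. Then $\det\rho=w$. The kernel of $\rho$ lies in $G^+$ and meets $G_x$ trivially. If it were nontrivial, it would be generated by a central involution other than $t$. So $\rho$ is faithful.

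Now suppose that there is no such $t$. It is then enough to find any embedding $\rho\colon G\to\OO5$. Indeed, $\rho\otimes(w\cdot\det\rho)$ has determinant $w$, and a nontrivial element of its kernel would be an element of $G^+$ with $\rho(g)=-I$.

Assume that $G^+$ contains a nontrivial abelian normal subgroup of $G$. Choose a minimal one, $N$, which is an elementary abelian $p$-group. There are four possibilities for $\Sigma^N$, and the last two occur only for $p=2$.

(i) {\it $\Sigma^N=S^2$.} Lemma \ref{lem:sphere} applies.

(ii) {\it $\Sigma^N=\{x,y\}$.} Take the sum of an extension of $T_x$ and the sign of the permutation of $\{x,y\}$.

(iii) {\it $\Sigma^N$ is a circle $\Gamma$.} Then $N$ is the diagonal subgroup $\ZZ_2^2$ of the group $\SO3$ acting normally to $\Gamma$. Its three involutions fix three $2$-spheres, each cut by $\Gamma$ into two discs. The action of $G$ on these three pairs of discs gives a homomorphism to the signed permutation matrices in $\OO3$. The action on $\Gamma$ gives a homomorphism to $\OO2$. An element of both kernels acts trivially on $T_x$ for $x\in\Gamma$. Hence $G\subset\OO3\times\OO2$.

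(iv) {\it $\Sigma^N=\emptyset$.} Then $N$ has rank at least $2$, and $U_N$ is a sum of nontrivial characters $\alpha_1,\dots,\alpha_5$, permuted by $G$. The dual of $N$ is a simple $\FF_2G$-module. So the product of the characters in any orbit is trivial, and each orbit has at least three elements. It follows that the $\alpha_i$ are distinct and form one orbit. Some element of $G$ permutes them cyclically. As $\FF_2^5/\langle(1,\dots,1)\rangle$ is irreducible under a $5$-cycle, the only relation among them is $\alpha_1\cdots\alpha_5=1$.

Thus $N_i=\ker\alpha_i$ fixes exactly two points $x_i^\pm$, which are interchanged by $N\setminus N_i$. The action on these five disjoint pairs gives a homomorphism from $G$ to the signed permutation matrices in $\OO5$. Its kernel $M$ meets $N$ trivially and so centralizes $N$. Now $T_{x_1^+}$ is the sum of four distinct characters of $N_1$, so $M$ preserves the four corresponding lines. They are tangent to the circles $\Sigma^{N_1\cap N_j}$, $j=2,\dots,5$. On each of these circles $M$ fixes the four points $x_1^\pm,x_j^\pm$, and therefore every point. Hence $M=1$.

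Finally assume that $G^+\ne1$ contains no nontrivial abelian normal subgroup of $G$. The socle $L$ of $G^+$ is then a product of copies of $A_5$ and $A_6$. If there were two factors, $A_4\times A_5$ would act on $\Sigma$ preserving orientation, and would embed in $\OO5$ by the cases already treated. But its faithful representations have dimension at least $6$. So $L$ is $A_5$ or $A_6$, and $C_G(L)\cap G^+=1$.

The automorphisms of $A_6$ which do not come from $S_6$ interchange its two classes of elements of order $3$. If $G$ induced one of them, the four subgroups of order $3$ in $\ZZ_3^2\subset A_6$ would have fixed sets of the same dimension $0$ or $2$, contrary to Borel's formula. So in both cases $G/C_G(L)$ embeds in $S_6$. Together with $w$, this embeds $G$ in $S_6\times\{\pm I\}\subset\OO5$.
\end{proof}

The proof of Proposition \ref{prop:ext} uses the following theorem (\cite[Theorem 7.27]{AB}; for the locally linear case see \cite[\S14B]{W} and \cite[\S1]{CKS}).

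\medskip
{\bf Atiyah--Bott Theorem}: {\it If a cyclic group of orientation preserving homeomorphisms acts locally linearly on $\Sigma$, fixing $x$ and $y$ and acting freely elsewhere, then $T_x\cong T_y$.}
\medskip

It also uses the following key lemma.

\begin{lemma}\label{lem:key}
Let $Q=\langle a,b\mid a^{2m}=1,\ b^2=a^m,\ bab^{-1}=a^{-1}\rangle$, $m\ge2$, act locally linearly on $\Sigma$. Suppose that $A=\langle a\rangle$ fixes $x$ and $y$ and acts freely elsewhere, and that $b$ interchanges $x$ and $y$. Then the two rotation planes of $A$ in $T_x$ are isomorphic representations.
\end{lemma}

\begin{proof}
Choose the generator $a$ and an odd integer $s$ prime to $m$, with $0<s<m$, so that $a$ rotates the first plane and $a^s$ rotates the second plane through $\pm\pi/m$. We must show that $s=1$.

Remove from $\Sigma$ the interiors of a small $A$-invariant linear disc about $x$ and of its image under $b$. We obtain a free $Q$-manifold $Y$, which is a homology cobordism between two spheres $\partial_0$ and $\partial_1$. Compact topological manifolds have preferred simple homotopy types, compatible with finite coverings and with Poincar\'e duality \cite[Essay III]{KS}, so the usual rules for torsion \cite{Mi} apply. (Alternatively, one can use a handle decomposition of $(Y/Q)\times\CC P^2$. This cubes all the torsions below and does not affect the argument.)

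Let $u_i\in(\ZZ A)^\times/\pm A$ be the determinant of the torsion of the acyclic $\ZZ A$-complex $C_*(Y,\partial_i)$. Let the bar denote the involution $a\mapsto a^{-1}$. Duality in dimension $4$ gives $u_1=\bar u_0^{-1}$, while the homeomorphism $b$ gives $u_1=\bar u_0$. Hence $u_0^2\in\pm A$, and $|\psi(u_0)|=1$ for every complex character $\psi$ of $A$. By Parseval's identity the squares of the coefficients of $u_0$ add up to $1$. So $u_0\in\pm A$.

Choose a cellular $\ZZ Q$-basis $\{e_i\}$ of $C_*(Y)$, regarded as a complex of right modules, and use $\{e_i,e_ib\}$ as a $\ZZ A$-basis. By the previous paragraph, the Reidemeister torsion of $Y/A$ agrees with that of the lens space $\partial_0/A$ up to a trivial unit. That is, there are a sign $\varepsilon$ and an integer $k$ such that
\begin{equation}\label{eq:tors}
\tau_\psi(Y/A)=\varepsilon\,\zeta^k(\zeta-1)(\zeta^s-1)\qquad\text{whenever }\zeta=\psi(a)\neq1 .
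\end{equation}

Suppose that $\zeta^m=-1$. Then $a\mapsto\zeta$, $b\mapsto\mathbf j$ is a homomorphism from $Q$ to the unit quaternions, and
$$C_*(Y)\otimes_{\ZZ A}\CC_\psi=C_*(Y)\otimes_{\ZZ Q}\HH .$$
So $\tau_\psi(Y/A)$ is the complex determinant of an invertible quaternionic matrix, and is therefore a positive real number.

Write $\zeta=e^{\pi ij/m}$ with $j$ odd. With $k'=k+(s+1)/2$, formula \eqref{eq:tors} now says that
$$-\varepsilon\,\zeta^{k'}\sin\frac{\pi j}{2m}\,\sin\frac{\pi sj}{2m}>0\qquad\text{for all odd }j .$$
Taking $j=1$ shows that $m$ divides $k'$, so $\zeta^{k'}$ does not depend on $j$. The product of the two sines therefore has constant sign, and it is positive for $j=1$. Suppose that $s\ge3$. The open interval $(2m/s,\,4m/s)$ has length greater than $2$, so it contains an odd integer $j$, and $j<2m$. For this $j$ the first sine is positive and the second is negative. Hence $s=1$.
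\end{proof}

For the rest of the section $\{x,y\}$ is an orbit, $H=G_x$, $H^+=H\cap G^+$ and $V=T_x$. Fix $\lambda\in G\setminus H$. The conjugate representation $V^\lambda$ is $T_y$.

\begin{lemma}\label{lem:red}
{\rm (a)} $V^\lambda\cong V$.

{\rm (b)} $V$ extends to $G$ if its class lies in the image $\mathcal I$ of $\Res\colon RO(G)\to RO(H)$.

{\rm (c)} It suffices to prove Proposition \ref{prop:ext} for supersolvable groups.
\end{lemma}

\begin{proof}
(a) We compare $T_x$ and $T_y$ on each cyclic subgroup $\langle h\rangle\subset H$. If $h^2=1$, then $\Sigma^h$ has the same dimension at $x$ and at $y$, by Smith theory. If a subgroup of prime order of $\langle h\rangle\cap G^+$ fixes a $2$-sphere, apply Lemma \ref{lem:sphere} to $\langle h\rangle$. In the remaining case $h$ preserves orientation, because the square of an element of $\OO4\setminus\SO4$ fixes a plane. Then $\langle h\rangle$ acts freely off $\{x,y\}$, and the Atiyah--Bott Theorem applies.

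(b) Let $W$ be an irreducible representation of $H$. Either $\Ind_H^GW$ is irreducible and restricts to $W\oplus W^\lambda$, or it is a sum of two representations each restricting to $W$. So the restrictions of two irreducible representations of $G$ are either isomorphic or disjoint. A representation which is an integral combination of such restrictions is therefore a nonnegative combination.

(c) By Solomon's induction theorem \cite[Theorem 8.10]{Is}, the trivial character is an integral combination of characters $\Ind_K^G1$, where each $K$ is an extension of a cyclic normal subgroup by a group of prime power order. Such groups are supersolvable. By (b) it is enough to show that $V\cdot\Res_H\Ind_K^G1\in\mathcal I$ for each $K$. If $K\subset H$, this product is $\Res_H\Ind_K^G(V|_K)$, by (a). If $K\not\subset H$, it is $\Ind_{K\cap H}^H(V|_{K\cap H})$. This equals $\Res_H\Ind_K^GE$, where $E$ is an extension of $V|_{K\cap H}$ to $K$, which exists by the supersolvable case.
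\end{proof}

\begin{obs}\label{obs:cliff}
Let $N\subset H$ be normal in $G$, and suppose that $V|_N$ has exactly two isotypic components $V_1,V_2$. By Lemma \ref{lem:red}(a), $G$ permutes their isomorphism types. Let $G_1$ be the subgroup preserving each type. If $V_1$ and $V_2$ extend from $H\cap G_1$ to $G_1$, then $V$ extends to $G$.
\end{obs}

\begin{proof}
If $G_1=G$, add the two extensions. Otherwise induce an extension of $V_1$ from $G_1$ to $G$. If $G_1=H$, the result restricts to $V_1\oplus V_1^\lambda\cong V$. If $G_1\neq H$, it restricts to $\Ind_{H\cap G_1}^HV_1\cong V$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
We may assume that $G$ is supersolvable. If a normal subgroup of prime order, contained in $H^+$, fixes a $2$-sphere, then $V\oplus\RR\in\mathcal I$ by Lemma \ref{lem:sphere}, and we are done. So we assume that every such subgroup has fixed set $\{x,y\}$.

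Let $A$ be maximal among the abelian normal subgroups of $G$ contained in $H^+$. Then $C_{H^+}(A)=A$. For otherwise $C_{H^+}(A)/A$ would contain a normal subgroup of $G/A$ of prime order, and its preimage would be abelian.

\smallskip
{\it Stage 1: $A$ is not cyclic.} By supersolvability $A$ contains a normal subgroup $N\cong\ZZ_p^2$ of $G$, and $N$ contains a normal subgroup of $G$ of order $p$. If $p=2$, the latter acts on $V$ as $\{\pm I\}$, by our assumption. So for every $p$ the restriction $V|_N$ is a sum of two isotypic planes $V_1,V_2$, whose kernels are distinct subgroups of order $p$. These kernels fix $2$-spheres $S_1,S_2$ through $x$, with normal planes $V_2,V_1$. The group $G_1$ of Observation \ref{obs:cliff} preserves both spheres. By Lemma \ref{lem:sphere}, $\nu_{S_1}$ and $\nu_{S_2}$ extend the two planes to $G_1$. Hence $V$ extends.

\smallskip
{\it Stage 2: $|A|\le2$.} Then $H^+=A$ acts as a subgroup of $\{\pm I\}$, and it contains the square of every element of $G$. If $H=\{\pm I\}$, then $V$ is four times the sign character, and is the restriction of an induced representation.

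In all other cases we claim that $G$ is elementary abelian, so that every representation of $H$ extends. This is clear if $H^+=1$. Otherwise $H=\{\pm I,\pm r\}$ with $\det r=-1$. Since $r^2$ fixes a plane, $r^2=I$, and we may choose $r$ so that $\Sigma^r$ is a circle. No other element of $H$ has a circle as its fixed set, so $G$ preserves $\Sigma^r$. The element $-I$ reverses the orientation of this circle, and so is not a square in $G$. This proves the claim.

\smallskip
{\it Stage 3: $A$ is cyclic of order at least $3$.} By our assumption $A$ acts freely off $\{x,y\}$. So $V|_A=V_1\oplus V_2$ is a sum of two faithful rotation planes. An element of $H$ which centralizes $A$ is complex linear for a suitable complex structure on $V$, so it lies in $C_{H^+}(A)=A$. Thus $B=C_G(A)$ satisfies $B\cap H=A$. It follows that $|B:A|\le2$ and that $B$ is abelian.

Extend a complex character of $A$ which defines $V_1$ to a character of $B$, and let $E$ be the corresponding real plane. The stabilizer $G_1$ of the isomorphism type of $V_1$ consists of the elements of $G$ which centralize or invert $A$.

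Suppose that $V_1\cong V_2$, so that $G_1=G$. If $H=A$, then $V=\Res_H\Ind_H^GV_1$. Otherwise $|H:A|=2$, the elements of $H\setminus A$ invert $A$, and $G=BH$. The character of $V$ then vanishes off $A$, and so
$$V\cong\Ind_A^HV_1\cong\Res_H\Ind_B^GE .$$

Suppose that $V_1\not\cong V_2$. We claim that every $g\in G_1\setminus B$ is an involution. If $g\in H$, then $g$ acts as a reflection on each $V_i$, and the claim holds. If $g\notin H$, then $g^2\in B\cap H=A$. As $g$ both inverts and commutes with $g^2$, we have $g^4=1$. If $g^2\ne1$, the group $\langle A,g\rangle$ satisfies the hypotheses of Lemma \ref{lem:key}, which gives $V_1\cong V_2$. This contradiction proves the claim.

Consequently either $G_1=B$, or $G_1=B\rtimes\langle g\rangle$ with $g$ an involution inverting $B$. In either case $E$ extends to $G_1$, with the elements outside $B$ acting as reflections. Its restriction to $H\cap G_1$ has the same character as $V_1$. So $V_1$ extends to $G_1$, and likewise so does $V_2$. Observation \ref{obs:cliff} finishes the proof.
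\end{proof}

This proves Theorem \ref{thm:A}.

\section{A smooth action of a non-orthogonal group on $S^5$}

We first construct a simply connected $5$-manifold on which the group acts with the desired singular set. We then kill its homology by surgery on free orbits. Since the group has odd order, the only difficulty is a finiteness obstruction.

Put $p=7$ and $q=769$. We use only the following properties of these primes:
\begin{equation}\label{eq:pq}
\begin{gathered}
p\equiv q\equiv1\pmod 3,\qquad p,q\not\equiv1\pmod 9,\\
p\text{ has order }(q-1)/3\text{ mod }q,\qquad q\text{ has order }(p-1)/3\text{ mod }p .
\end{gathered}
\end{equation}
To check them, note that $769\equiv-1\pmod 7$, and that repeated squaring of $7$ modulo $769$ gives $49,\,94,\,377,\,633,\,40,\,62,\,-1$. So $7$ has order $256$.

Let $\eta=e^{2\pi i/9}$. Let $P\subset\mathrm U(3)$ be generated by $d=\mathrm{diag}(\eta,\eta^4,\eta^7)$ and a cyclic permutation matrix $s$. It has order $27$, and its center $Z$ consists of the scalars of order dividing $3$. The subgroups $P_p=\langle d\rangle$ and $P_q=\langle ds\rangle$ are cyclic of order $9$ and meet in $Z$. The noncentral subgroups of order $3$ are all conjugate to $K=\langle s\rangle$.

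Let $C=C_p\times C_q$ be cyclic of order $pq$. Let $P$ act on $C_p$ with kernel $P_p$, and on $C_q$ with kernel $P_q$. Define
$$G=C\rtimes P,\qquad G_p=C_p\rtimes P,\qquad G_q=C_q\rtimes P,\qquad A=C\times Z .$$
Then $A$ is cyclic and normal, and $G/A\cong\ZZ_3^2$ acts freely on the faithful characters of $C$. Every subgroup of prime order is $C_p$, $C_q$, $Z$ or a conjugate of $K$, and $N_G(K)=K\times Z$.

\medskip
{\bf Note.} By Clifford's theorem, an irreducible complex representation of $G$ has dimension at least $3$ if it is nontrivial on $C_p$ or on $C_q$, and at least $9$ if it is nontrivial on both. Since $|G|$ is odd, no nontrivial irreducible representation is self-conjugate. Hence every faithful real representation of $G$ has dimension at least $12$.
\medskip

\noindent{\it Construction of the action in Theorem \ref{thm:B}.}
Let $V_0=\CC^3$, with $G$ acting through $P$. Choose orthonormal eigenbases $e_j=s^je_0$ of $d$ and $e_j'=s^je_0'$ of $ds$, for $j=0,1,2$. Since $ds$ permutes the lines $\CC e_j$ cyclically, all the inner products $\langle e_i,e_j'\rangle$ are nonzero. Hence any three of these six vectors are linearly independent.

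Let $\lambda_p$ be a character of $C\rtimes P_p$ which is faithful on $C_p$ and trivial on $C_q$, and whose $p$-th power is the character of the line $\CC e_0$. Define $\lambda_q$ on $C\rtimes P_q$ in the same way, using $\CC e_0'$. Let $V_p=\Ind^G\lambda_p$ and $V_q=\Ind^G\lambda_q$. In monomial coordinates $z_j$ and $z_j'$, permuted by $s$, the maps $z\mapsto\sum z_j^pe_j$ and $z'\mapsto\sum (z_j')^qe_j'$ to $V_0$ are equivariant. Put
$$Y=\Bigl\{(z,z')\in S(V_p\oplus V_q)\ \Big|\ \sum z_j^p\,e_j=\sum (z_j')^q\,e_j'\Bigr\}.$$
At a nonzero solution of these weighted homogeneous equations at least four coordinates are nonzero, so the Jacobian has rank $3$. Thus $Y$ is the link of an isolated complete intersection singularity of complex dimension $3$. It is a closed smooth $5$-manifold, and it is simply connected \cite{Ha}. As $G$-vector bundles,
\begin{equation}\label{eq:frame}
TY\oplus\RR\oplus V_0\cong V_p\oplus V_q .
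\end{equation}

Projection gives $G$-maps $Y\to S(V_p)$ and $Y\to S(V_q)$, of degrees $q^3$ and $p^3$. Their existence shows that $C_p$, $C_q$ and $Z$ act freely on $Y$. So $A$ acts freely, and every nontrivial isotropy group is conjugate to $K$. The fixed set $Y^K$ is given by one equation $z_0^p=c\,(z_0')^q$ with $c\neq0$. It is a circle, and it maps to the $K$-fixed circles of $S(V_p)$ and $S(V_q)$ with degrees $q$ and $p$. The singular set of $Y$ is $G\times_{K\times Z}Y^K$.

Let $D$ be a closed invariant tubular neighborhood of the singular set, and let $Y_0$ be the closure of its complement. The singular set has codimension $4$, so $Y_0$ is simply connected and $\pi_2(Y_0)=\pi_2(Y)$. Attach finitely many free orbits of $3$-cells to $Y_0$ to kill this group, and call the result $Y_0'$. The complex $Y'=Y_0'\cup D$ is $2$-connected. Its reduced homology consists of $H_5=\ZZ$ and the torsion-free module $\Pi=H_3(Y')$.

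\begin{claim}
$\Pi$ is a stably free $\ZZ G$-module.
\end{claim}

\begin{proof}[Proof of Theorem \ref{thm:B}, assuming the Claim]
After attaching further orbits of $3$-cells trivially, we may assume that $\Pi$ is free. The map $\pi_3(Y_0')\cong H_3(Y_0')\to\Pi$ is onto, because $H_3(D,\partial D)=0$. Attach free orbits of $4$-cells to $Y_0'$ along lifts of a basis of $\Pi$, obtaining $X_0$. Then $X=X_0\cup D$ is homotopy equivalent to $S^5$, and the inclusion $Y\subset X$ has degree one.

Both $X$ and $(D,\partial D)$ satisfy Poincar\'e duality. By excision and the five lemma, so does $(X_0,\partial D)$. As $G$ is finite and acts freely on the simply connected complex $X_0$, the quotient $(X_0/G,\partial D/G)$ is a finite oriented Poincar\'e pair with fundamental group $G$. By \eqref{eq:frame} the stable tangent bundle of $Y_0/G$ is pulled back from $BG$, so it extends over $X_0/G$. Hence $Y_0/G\to X_0/G$ is a degree one normal map which is the identity on the boundary.

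Its surgery obstruction lies in $L_5^h(\ZZ G)$. This group is zero, by Bak's theorem that the odd-dimensional surgery groups of groups of odd order vanish \cite{Bak}. So smooth surgery in the interior makes the map a homotopy equivalence \cite[\S6]{W}. Pass to the universal cover and glue $D$ back in. The result is a smooth homotopy $5$-sphere with a smooth $G$-action, whose nontrivial isotropy groups have order $3$. It is diffeomorphic to $S^5$ \cite{KM}. The action preserves orientation since $|G|$ is odd, and $G\not\subset\OO{11}$ by the Note.
\end{proof}

We prepare for the proof of the Claim with two lemmas.

\begin{lemma}\label{lem:proj}
The module $\Pi$ is projective, and its class $\sigma\in\widetilde K_0(\ZZ G)$ restricts to zero on each of $G_p$, $G_q$ and $A$. Moreover, there is an $A$-map $Y'\to S(W)$ of degree one, where $W$ is the sum of the three $K$-conjugates of a faithful character of $A$.
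\end{lemma}

\begin{proof}
Choose $k>0$ with $kq\equiv1\pmod{27p}$. Follow the projection $Y\to S(V_p)$ by the coordinatewise $k$-th power map to $S(\Ind^G\lambda_p^k)$, and extend over the $3$-cells. We obtain a $G_p$-map $\phi$ on $Y'$ of degree $(kq)^3$. For the group $G_p$, source and target both have singular set $G_p\times_{K\times Z}S^1$, and $\phi$ has degree $kq$ on each circle.

The mapping cone of $\phi$, taken relative to the mapping cone of its restriction to the singular sets, therefore gives a finite complex of free $\ZZ G_p$-modules. Its nonzero homology modules are
$$H_2=\Ind_{K\times Z}^{G_p}\ZZ/kq,\qquad H_4=\Pi,\qquad H_5=\ZZ/(kq)^3,$$
where the cyclic modules have trivial action. For a finite group $L$ and $m=1+c|L|$, multiplication by $1+c\sum_{g\in L}g$ gives a resolution $0\to\ZZ L\to\ZZ L\to\ZZ/m\to0$. So $H_2$ and $H_5$ have finite free resolutions, and hence so does $\Pi$ over $\ZZ G_p$. Being torsion-free, $\Pi$ is projective and stably free over $\ZZ G_p$.

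The same holds for $G_q$, using an integer $k'$ with $k'p\equiv1\pmod{27q}$. These two subgroups contain Sylow subgroups of $G$ for all primes, so $\Pi$ is projective over $\ZZ G$.

Choose $W$ to agree with $\Ind^G\lambda_p^k$ on $C_p\times Z$ and with $\Ind^G\lambda_q^{k'}$ on $C_q\times Z$. This is possible since $k\equiv k'\equiv1\pmod3$. By obstruction theory, the degrees of the equivariant maps from a free closed oriented $5$-manifold to a free $5$-sphere form one full residue class modulo the order of the group. For $A$-maps $Y\to S(W)$, the maps just constructed show that this class is $1$ modulo $3p$ and modulo $3q$. So there is an $A$-map of degree one, and it extends over $Y'$. Its mapping cone gives a finite free $\ZZ A$-complex whose only homology is $\Pi$. Hence $\Pi$ is stably free over $\ZZ A$.
\end{proof}

We use the idelic description of $\widetilde K_0(\ZZ G)$ ({\it cf.} \cite[Chapters I, II]{Fr}). For $|G|$ odd, this group is the quotient of the group of finite ideles $f=(f_\ell)$ of the center of $\QQ G$ by the principal ideles and by $\prod_\ell\Nrd((\ZZ_\ell G)^\times)$. Here $\ell$ runs over the primes, and $\ZZ_\ell$ now denotes the $\ell$-adic integers. A projective module is represented by the reduced norms of the matrices which compare a $\QQ G$-basis with $\ZZ_\ell G$-bases.

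We regard $f_\ell$ as a Galois equivariant function on the irreducible complex characters, extended multiplicatively to virtual characters. Restriction to a subgroup $L$ is given by $\psi\mapsto f(\Ind_L^G\psi)$. An integral combination $\theta$ of permutation characters acts by $(\theta f)(\chi)=f(\theta\chi)$, and $\Ind_L^G1$ acts as restriction to $L$ followed by induction.

\begin{lemma}\label{lem:idele}
For a suitable generator $g$ of $A$, put $t=\prod_{j=0}^2(s^jgs^{-j}-1)\in\ZZ A$. Then one of $\pm\sigma$ is represented by an idele $f$ such that
$$f_\ell(\Ind_A^G\psi)=\psi(\tilde t\,u_\ell)\qquad\text{for all characters $\psi$ of $A$ and all }\ell .$$
Here $u_\ell\in(\ZZ_\ell A)^\times$, and $\tilde t\in(\QQ A)^\times$ agrees with $t$ at all nontrivial characters.
\end{lemma}

\begin{proof}
After stabilizing, choose a $\QQ G$-basis $\beta$ of $\Pi\otimes\QQ$ and a $\ZZ A$-basis $\beta'$ of $\Pi$. Let $\delta\in(\QQ A)^\times$ be the determinant comparing them over $\QQ A$. The idele defined by $\beta$ restricts on $A$ to $\delta$ times an element of $\prod_\ell(\ZZ_\ell A)^\times$.

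Give $Y'$ a finite $G$-CW structure. Its nonfree cells form equally many orbits of type $G/K$ in dimensions $0$ and $1$. Splitting the rational cellular chain complex over $\QQ G$ gives the usual isomorphism
$$C_{\rm even}\oplus H_{\rm odd}\longrightarrow C_{\rm odd}\oplus H_{\rm even}.$$
The cells, the basis $\beta$ and generators of $H_0$ and $H_5$ identify both sides with one module $(\QQ G)^a\oplus\QQ[G/K]^b\oplus\QQ$. So this isomorphism has a reduced norm $\Delta$, which is a principal idele.

Since $A$ acts freely, $\Delta(\Ind_A^G\psi)$ for $\psi\ne1$ is the Reidemeister torsion of $Y'/A$ at $\psi$, computed with the homology basis $\beta$. If $\beta'$ is used instead, the torsion changes by $\psi(\delta)^{\pm1}$. By the degree one map of Lemma \ref{lem:proj}, it then equals the torsion of the lens space $S(W)/A$ up to a unit of $\ZZ A$. The latter torsion is $\psi(t)$, where $g$ is the element on which the first summand of $W$ takes the value $e^{2\pi i/|A|}$. Multiplying our idele by $\Delta^{\pm1}$, and inverting it if necessary, gives $f$.
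\end{proof}

\begin{proof}[Proof of Claim]
We show that $9\sigma=0$, and that $\sigma$ has order prime to $3$.

The quotient $G/(C_q\rtimes P_p)$ is a Frobenius group of order $3p$. Put $\pi_p=\Ind_{G_q}^G1$ and $r_p=\Ind_{C_q\rtimes P_p}^G1$. On an element whose image in this quotient has order $1$, $p$ or $3$, the pair $(\pi_p,r_p)$ takes the value $(p,3p)$, $(0,0)$ or $(1,0)$ respectively. Therefore
$$\Ind_{C\rtimes P_p}^G1=3-3\pi_p+r_p ,$$
and the virtual character
$$\theta_p=p-p\,\pi_p+\tfrac{p-1}{3}\,r_p$$
vanishes except on elements whose image has order $p$. By Lemma \ref{lem:proj}, $\pi_p$ and $r_p$ annihilate $\sigma$. The same statements hold with $p$ and $q$ interchanged. Since $\Ind_A^G1$ is the product of $\Ind_{C\rtimes P_p}^G1$ and $\Ind_{C\rtimes P_q}^G1$, and $\sigma$ restricts to zero on $A$, we get
\begin{equation}\label{eq:nine}
9\sigma=0,\qquad \theta\sigma=pq\,\sigma,\qquad\text{where }\theta=\theta_p\theta_q .
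\end{equation}
Note that $\theta$ is supported on the set $A^\sharp$ of elements of $A$ whose order is divisible by $pq$.

Let $\alpha$ and $\gamma$ denote nontrivial characters of $C_p$ and $C_q$, and let $\xi$ denote any character of $Z$. The characters $\Ind_A^G(\alpha\gamma\xi)$ are irreducible, and we call them the {\it top} characters. Put
$$\Theta(\alpha\gamma\xi)=\Ind_A^G\bigl((\alpha-1)(\gamma-1)\xi\bigr).$$
This is supported on $A^\sharp$, and it is the top character $\Ind_A^G(\alpha\gamma\xi)$ plus a combination of characters which are not top.

Every virtual character supported on $A^\sharp$ is an integral combination of the $\Theta(\alpha\gamma\xi)$. Indeed, after subtracting such a combination we are left with a virtual character $\chi$ which is supported on $A^\sharp$ and has no top constituent. On $A=C_p\times C_q\times Z$ it satisfies
$$\chi(c,c',z)=\chi(c,1,z)+\chi(1,c',z)-\chi(1,1,z)=0 .$$

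With $f$ as in Lemma \ref{lem:idele}, define an idele $h$ by
$$h(\Ind_A^G\alpha\gamma\xi)=f(\Theta(\alpha\gamma\xi)),$$
and $h=1$ on the other irreducible characters. Then $f$ and $h$ agree on every $\Theta(\alpha\gamma\xi)$, and so $\theta f=\theta h$. By \eqref{eq:nine}, it remains to prove that the class of $h$ has order prime to $3$.

By Lemma \ref{lem:idele},
$$h_\ell(\Ind_A^G\alpha\gamma\xi)=(\alpha\gamma\xi)(t)\cdot\frac{\xi(\tilde t\,)}{(\alpha\xi)(t)\,(\gamma\xi)(t)}\cdot\frac{(\alpha\gamma\xi)(u_\ell)\,\xi(u_\ell)}{(\alpha\xi)(u_\ell)\,(\gamma\xi)(u_\ell)} .$$
The middle factor does not depend on $\ell$ and is Galois equivariant. By the form of $t$, it is unchanged when $\alpha$ or $\gamma$ is replaced by a $G$-conjugate. So it defines a principal idele, and we divide $h$ by it.

Let $\zeta$ be a primitive $pq$-th root of unity, and consider the quotient ring $R=\ZZ[\zeta][Z]$ of $\ZZ A$. Each factor of $t$ maps to an element $\zeta'z-1$, where $z\in Z$ and $\zeta'$ has order $pq$. This is a unit of $R$, because it divides the cyclotomic unit $\zeta'^3-1$. The last factor in the formula is given by a unit of $R_\ell=R\otimes\ZZ_\ell$. So the top component of $h_\ell$ is now a $G/A$-invariant unit of $R_\ell$. We consider the primes $\ell$ in turn.

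Suppose that $\ell\ne p,q$. Then $R_\ell$ is a direct factor of $\ZZ_\ell A$, and it is an unramified Galois extension of its ring of $G/A$-invariants. These rings are complete and semilocal with finite residue fields, so the norm is surjective on units. Take a unit of $R_\ell$ whose norm is the top component of $h_\ell$, and extend it by $1$ to a unit of $\ZZ_\ell A$. Its reduced norm in $\ZZ_\ell G$ is $h_\ell$. Hence $h_\ell\in\Nrd((\ZZ_\ell G)^\times)$.

Suppose that $\ell=p$. Modulo any prime above $p$ we have $\alpha\equiv1$, so the last factor in the formula is congruent to $1$. The residue of a top value of $h_p$ therefore has the form
$$y=\prod_{a\in\mu}(\omega\kappa^a-1).$$
Here $\omega\in\FF_p$ satisfies $\omega^3=1$, the element $\kappa\in\overline\FF_p$ is a primitive $q$-th root of unity, and $\mu$ is the subgroup of order $3$ of $\FF_q^\times$. By \eqref{eq:pq}, the field $\FF_p(\kappa)$ has degree $n=(q-1)/3$, this number is prime to $3$, and $\FF_q^\times=\mu\times\langle p\rangle$. So the norm of $y$ to $\FF_p$ is
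$$y^{1+p+\dots+p^{n-1}}=\prod_{a=1}^{q-1}(\omega\kappa^a-1)=\begin{cases}(\omega^q-1)/(\omega-1)=1,&\omega\ne1,\\ q,&\omega=1.\end{cases}$$
By \eqref{eq:pq} again, this norm has order prime to $3$. The exponent $1+p+\dots+p^{n-1}$ is congruent to $n$ modulo $3$, so it is prime to $3$ as well. Hence $y$ has order prime to $3$.

It follows that some power of $h_p$, with exponent prime to $3$, is congruent to $1$ modulo the radical of the maximal order of the center of $\QQ_pG$. A further $p^r$-th power, for large $r$, lies in the open subgroup $\Nrd((\ZZ_pG)^\times)$. The case $\ell=q$ is symmetric.

So the class of $h$ has order prime to $3$. By \eqref{eq:nine} the same is true of $\sigma$, and $9\sigma=0$. Hence $\sigma=0$.
\end{proof}

This proves Theorem \ref{thm:B}. The Corollary follows from Theorems \ref{thm:A} and \ref{thm:B}, together with the linearity of locally linear actions on $S^n$ for $n\le3$.

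\end{document}
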